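\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}

\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\F{\mathcal{F}}

\title{Leaves, growth and codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the growth types of leaves of foliations of closed manifolds in every codimension at least two, and the superpolynomial ones for smooth foliations of codimension one.

\vspace{0.1cm} \noindent {\bf Keywords:} Foliations, growth types, trees, holonomy pseudogroups.

\vspace{0.1cm} \noindent {\bf MSC Subject:} 57R30, 53C12.
\end{abstract}

\maketitle

\section{Introduction and results}

A leaf of a foliation of a closed manifold inherits a metric of bounded geometry, unique up to bi-Lipschitz equivalence. The rate at which its balls grow is therefore an invariant of the foliation. We want to know which rates occur.

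\begin{defi}
For nondecreasing functions $v,w:\N\to\R_+$, write $v\preceq w$ if there is an integer $A$ such that $v(n)\leq Aw(An+A)+A$ for all $n$. They have the same \emph{growth type} if $v\preceq w\preceq v$. We call $v$ \emph{superpolynomial} if $n^d\preceq v$ for every $d$. The growth type of a leaf $L$ is that of $n\mapsto vol(B_L(o,n))$.
\end{defi}

The question grew out of the work of J. Plante \cite{Pl}. G. Hector \cite{He} found smooth codimension one foliations with a continuum of growth types which are neither polynomial nor exponential. J. Cantwell and L. Conlon analysed leaves of polynomial growth in class $C^2$ \cite{CC1}. They later recovered Hector's types in open sets without holonomy, and obtained fractional exponents in class $C^1$ \cite{CC3}. Further examples are due to N. Tsuchiya \cite{Ts} and M. Badura \cite{Ba2}; see also \cite{AC}. These works give particular families of types. For manifolds of bounded geometry which are not required to be leaves, growth was prescribed by Badura \cite{Ba1} and by R. Grimaldi and P. Pansu \cite{GP}. Every such manifold is a leaf of a compact foliated \emph{space} \cite{AB}, but some are not quasi-isometric to leaves in closed manifolds \cite{AH,Sc}.

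Bounded geometry forces the growth $v$ of a non-compact leaf to satisfy $n\preceq v\preceq 2^n$. From codimension two on, nothing else is required.

\begin{thm}\label{two}
Let $p\geq2$ and $q\geq 2$.
\begin{enumerate}
\item There is a $C^\infty$ foliation of a closed manifold, of dimension $p$ and codimension $q$, in which every growth type $v$ with $n\preceq v\preceq 2^n$ is the growth type of a leaf.
\item If $q\geq3$, the foliation can be chosen so that each of these types is realized by a leaf diffeomorphic to $\R^p$.
\end{enumerate}
\end{thm}

In codimension one the answer is different.

\begin{thm}\label{one}
Let $v\preceq 2^n$ be superpolynomial and let $2\leq k\leq\infty$. Then $v$ is the growth type of a leaf of a $C^k$ codimension one foliation of a closed manifold if and only if it has the growth type of $n^2w(n)$ for some nondecreasing function $w$.
\end{thm}

The examples for the ``if'' part follow the scheme of \cite{CC3}, and some of them may be found there or in \cite{Ba2}. The main point is the converse. A weaker restriction holds without any differentiability.

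\begin{thm}\label{zero}
Let $v$ be the growth of a non-compact leaf of a $C^0$ codimension one foliation of a closed manifold. There are integers $C$ and $d$ such that
$$\frac{v(r)}{r^d}\leq C\,\frac{v(CR)}{R}\qquad\text{for all }1\leq r\leq R.$$
\end{thm}

Among functions $v\succeq n$, this condition depends only on the growth type. It can fail. Let $r_0=32$ and $r_{j+1}=2^{\lceil\sqrt{r_j}\rceil}$. Let $v=2^{r_j}$ on $[r_j,r_{j+1})$, and $v=1$ before $r_0$. Then $v$ is superpolynomial and $v\preceq2^n$, but taking $r=r_j$ and $CR$ just below $r_{j+1}$ would give $r_{j+1}=O(r_j^d)$. So the bound $q\geq2$ in Theorem \ref{two} is optimal, even for $C^0$ foliations.

Two cases remain open in codimension one: the types which are not superpolynomial in class $C^k$, $k\geq2$, and the exact list in classes $C^0$ and $C^1$.

Theorem \ref{two} rests on the idea of \cite{GP}: build a tree of the prescribed growth, with one infinite trunk and finite branches, and plumb compact pieces along it. What we add is that, for a suitable choice of trees, finitely many local rules produce all of them at once. These rules can be carried out by diffeomorphisms of the plane. An outline is given in subsection \ref{scheme}.

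\section{Necessary conditions}

\subsection{Orbit graphs}

In this section $\F$ is a codimension one foliation of a closed connected manifold $M$. Passing to a double cover does not change growth types, so we assume that $\F$ is transversely oriented. The letters $c$ and $C$ denote positive constants which do not depend on the radii $n,r,R$.

We use the standard description of the holonomy pseudogroup given by a finite regular atlas and a shrinking of it, see \cite{CaC}. It provides
\begin{itemize}
\item a transversal $T$, identified with a bounded open subset of $\R$ with finitely many components;
\item a compact set $T'\subset T$ whose interior meets every leaf;
\item a finite symmetric set $S$ of increasing holonomy maps between open subintervals of $T$, and a number $\eta>0$.
\end{itemize}
A \emph{word} is a composition of elements of $S$. For a leaf $L$, make $L\cap T$ a graph by joining $x$ to $s(x)$ for $s\in S$. Call the step $x\to s(x)$ \emph{safe} if $x,s(x)\in T'$ and the closed $\eta$-neighbourhoods of $x$ and $s(x)$ lie in the domain and the range of $s$ respectively. The data can be chosen so that the following holds for every leaf $L$.
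\begin{itemize}
\item The graph $L\cap T$ is connected and quasi-isometric to $L$. It is finite if and only if $L$ is compact. Every vertex is within distance $1$ of $T'$.
\item Two vertices of $T'$ at distance $n$ are joined by at most $Cn$ safe steps.
\end{itemize}
For a $C^0$ foliation, the growth type of $L$ is by definition that of this graph.

Fix a non-compact leaf $L$ and a point $o\in L\cap T'$. Let $B(n)$ be the ball of radius $n$ about $o$ in the graph, and let $v(n)=|B(n)|$.

\subsection{Spheres cannot be small}

We prove Theorem \ref{zero}. Let $1\leq r\leq R$, $F=B(R)$ and $b=v(R)-v(R-1)\geq1$. At most $b$ points of $F$ have a neighbour outside $F$. For $x\in F$, let $\rho(x)$ be the number of points of $F$ smaller than $x$.

Let $s\in S$, and let $x<x'$ be points of $F$ with $s(x),s(x')\in F$. Since the domain of $s$ is an interval, $s$ maps $L\cap[x,x')$ bijectively onto $L\cap[s(x),s(x'))$. On each side, at most $b$ points of $F$ correspond to points outside $F$. Hence $\rho(x')-\rho(x)$ and $\rho(s(x'))-\rho(s(x))$ differ by at most $b$. So there is an integer $c_s$ such that
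$$|\rho(s(x))-\rho(x)-c_s|\leq b\qquad\text{whenever }x,s(x)\in F.$$
Every $x\in B(r)$ is joined to $o$ by at most $r$ steps inside $F$. Therefore
$$\rho(x)=\rho(o)+\sum_{s\in S}n_sc_s+e,\qquad 0\leq n_s\leq r,\quad |e|\leq rb.$$
As $\rho$ is injective,
$$v(r)\leq(r+1)^{|S|}(2rb+1)\leq3(r+1)^{|S|+1}\big(v(R)-v(R-1)\big).$$
Summing over the radii $R+1,\dots,2R$ gives $R\,v(r)\leq3(r+1)^{|S|+1}v(2R)$, which proves Theorem \ref{zero}.

\subsection{Near a proper leaf}

The square in Theorem \ref{one} is the product of two linear factors. The first comes from proper leaves.

\begin{lem}\label{gap}
Let $K$ be a leaf with $o\notin\overline K$. Let $z\in K$ be interior to $T'$ and isolated in $K\cap T$. There are an arbitrarily small $\delta>0$ and a constant $C$ such that the interval $I=(z,z+\delta)$ satisfies
$$|B(Cjr)\cap I|\geq j\,|B(r)\cap I|\qquad\text{for all }j,r\geq1.$$
The same holds on the left of $z$.
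\end{lem}

\begin{proof}
Choose $\eta_0\in(0,\eta]$ smaller than the distance in $\R$ from $o$ to $K\cap T$. Let $Z$ be the set of $z'\in K\cap T$ such that $(z',z'+\eta_0)\subset T\setminus K$. These intervals are disjoint, so $Z$ is finite. For each $z'\in Z$ fix a word $k_{z'}$ with $k_{z'}(z')=z$. Choose $\delta\leq\eta$ so small that $[z,z+\delta]\subset T'$, that $(z,z+\delta]$ misses $K$, and that each $k_{z'}^{-1}$ maps $[z,z+\delta]$ into $[z',z'+\eta_0]$.

Let $F=B(r)\cap I$, which we may assume nonempty, and let $y=\min F$. Follow a path of at most $Cr$ safe steps from $y$ to $o$, and carry the interval $[z,y]$ along. The next step is defined on the whole interval as long as its length is at most $\eta$. Stop when the length exceeds $\eta$, or when $o$ is reached. In both cases we obtain a word $h$ of length at most $Cr$ such that $h([z,y])$ has length at least $\eta_0$. The interior of this interval misses $K$, so $z'=h(z)$ belongs to $Z$.

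The word $g=h^{-1}\circ k_{z'}^{-1}$ has length at most $Cr$ and maps $[z,z+\delta]$ into $[z,y]$. Thus $F\subset[g(z+\delta),z+\delta)$. It follows that $F,g(F),\dots,g^{j-1}(F)$ are disjoint subsets of $B(Cjr)\cap I$.
\end{proof}

\subsection{Near a compact leaf}

The second factor comes from compact leaves. From now on $\F$ is of class $C^2$. Let $X$ be the union of the compact leaves contained in $\overline L$, and let $U=M\setminus X$.

\begin{lem}\label{compact}
\begin{enumerate}
\item $X$ is a finite union of leaves.
\item There is a compact set $T_0\subset T\cap\overline L\cap U$ which meets every leaf of $\overline L\cap U$ and satisfies $v(n)\leq Cn\,|B(Cn)\cap T_0|$ for $n\geq1$.
\item Assume that every minimal set in $\overline L$ is a compact leaf. For each compact set $E\subset T\cap\overline L\cap U$, one has $v(Cn)\geq cn\,|B(n)\cap E|$, with constants depending on $E$.
\end{enumerate}
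\end{lem}

\begin{proof}
Let $K\subset X$ be a leaf and let $z\in K$ be interior to $T'$. Suppose that $L$ accumulates on $z$ from the right; the left side is treated in the same way. For each $y$ in the finite set $K\cap T$, fix a word $k_y$ with $k_y(y)=z$, taking $k_z=\mathrm{id}$. The words $k_{s(y)}\circ s\circ k_y^{-1}$ form a finite symmetric set $H$. They fix $z$ and are defined on an interval $[z,z+\epsilon]\subset T'$. If $x\in T'$ lies slightly to the right of $y$, call $k_y(x)$ its \emph{coordinate}. Close to $K$, a safe step changes the coordinate by an element of $H$.

Suppose that $H$ has a common fixed point $x>z$ close to $z$. The points with coordinate in $(z,x)$ then form a set which is stable under safe steps. This set meets $L$, so it contains $o$. This is impossible for $x$ close enough to $z$. Since $H$ is symmetric, we can therefore shrink $\epsilon$ so that the increasing continuous map $a=\min_{h\in H}h$ satisfies $a(x)<x$ on $(z,z+\epsilon]$. The intervals
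$$D_k=\big(a^{k+1}(z+\epsilon),\,a^k(z+\epsilon)\big],\qquad k\geq0,$$
partition the \emph{collar} $(z,z+\epsilon]$. The map $a$ sends $D_k$ onto $D_{k+1}$, and moves each point a bounded distance in its orbit graph.

(1) No compact leaf meets a collar, because $a^k(x)\to z$. On a side of $z$ where $L$ does not accumulate, $\overline L$ has no points near $z$. So $K$ is isolated among the leaves of $X$. The union of all compact leaves of $\F$ is closed, by a theorem of A. Haefliger \cite{Ha}. Hence $X$ is compact and has finitely many leaves.

(2) Take the finitely many collars so small that no point has two coordinates. Say that a point of $T'$ has \emph{depth} $k$ if its coordinate lies in some $D_k$, and depth $0$ if it has no coordinate in a collar. Let $T_0$ be the closure of the set of points of depth $0$ in $T'\cap\overline L\cap U$. It does not meet $X$. A point of depth $k\geq1$ is sent into $D_0$ by $a^{-k}\circ k_y$, so $T_0$ meets every leaf of $\overline L\cap U$.

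Every $h\in H$ satisfies $h\geq a$. So a safe step which ends at large depth increases the depth by at most $1$, and the depth is at most $Cn$ on $B(n+1)\cap T'$. The maps $a^{-k}\circ k_y$, together with the identity at depth $0$, thus send $B(n+1)\cap T'$ into $B(Cn)\cap T_0$, with fibres of size at most $Cn$. Finally $v(n)\leq C|B(n+1)\cap T'|$.

(3) The leaf through any point of $E$ accumulates on $X$, so it meets the interior of a collar. By compactness, there are finitely many words and finitely many intervals $D_k$ such that each point of $E$ is sent by one of the words into one of the intervals. A fixed proportion of $B(n)\cap E$ is therefore sent injectively to a set $F\subset B(n+C)$ contained in a single $D_k$. The sets $a^j(F)$, $0\leq j\leq n$, are disjoint and lie in $B(Cn)$.
\end{proof}

\subsection{The quadratic factor}

A \emph{minimal set of $U$} is a minimal nonempty saturated subset which is closed in $U$. Such a set $Y$ is of one of three kinds: a single leaf with $Y\cap T$ discrete, an open set, or \emph{exceptional}. We use the generalized Sacksteder theorem, see \cite{Sa}, \cite{CC2} and \cite[Chapter 8]{CaC}: \em in a $C^2$ foliation of a closed manifold, an exceptional minimal set of an open saturated set contains a point which is fixed by a holonomy map with derivative less than $1$ there.\em

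\begin{prop}\label{square}
Either $v\preceq n^d$ for some $d$, or $v$ has the growth type of $n^2w(n)$ with $w$ nondecreasing.
\end{prop}

\begin{proof}
The exponential type has the required form, so we assume that $\liminf\frac1n\log v(n)=0$. Since $T_0$ is compact, the closure of every leaf of $\overline L\cap U$ contains a minimal set of $U$. Let $Y\subset\overline L$ be such a set.

\emph{The set $Y$ is not exceptional.} Otherwise, some word $f$ contracts an interval $I$ around a point $x\in Y$. The orbit of $x$ accumulates on $x$, so some word $g$ satisfies $g(x)\in I\setminus\{x\}$. For $N$ large, $f^N$ and $g\circ f^N$ map $I$ to disjoint subintervals of $I$. As $L$ meets $I$, we get $v(Cn)\geq2^n$, a contradiction.

\emph{If $Y$ is open, then $v\preceq n^d$.} This is Plante's argument \cite{Pl}. In this case $L\subset Y$. Fix a compact interval $J\subset Y\cap T$, and let $u(n)=|B(n)\cap J|$. Since $u\leq v$, there are integers $n_i$ with $u(n_i+i)/u(n_i-i)\to1$. By minimality, any compact set $E\subset Y\cap T$ is covered by finitely many open sets, each sent into $J$ by a word. Hence
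$$|E\cap B(n_i)|=O(u(n_i)),\qquad |E\cap B(n_i+1)\setminus B(n_i-1)|=o(u(n_i)).$$
So the counting measures of the balls $B(n_i)$, divided by $u(n_i)$, subconverge to an $S$-invariant Radon measure $\mu$ on $Y\cap T$ with $\mu(J)\geq1$. All orbits are dense in $Y\cap T$, so $\mu$ has full support and no atoms. Use primitives of $\mu$ as coordinates on the components of $Y\cap T$. Each $s\in S$ becomes a translation on each component of the part of its domain lying in $Y$. There are finitely many such components, because $X\cap T$ is finite. Finitely many translations generate polynomial growth.

\emph{In the remaining case,} every minimal set of $U$ in $\overline L$ is a single leaf, closed in $U$ and meeting $T$ in a discrete set. A minimal set of $\F$ in $\overline L$ lies either in $X$ or in $U$, and in the second case it would be a compact leaf outside $X$. So Lemma \ref{compact}(3) applies. If $L$ is itself a minimal set of $U$, then $L\cap T_0$ is finite and $v\preceq n$ by Lemma \ref{compact}(2).

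Otherwise, for each minimal set $K$ of $U$ in $\overline L$ we have $o\notin\overline K$. Choose $z\in K$ interior to $T'$, and $\delta$ as in Lemma \ref{gap} for both sides of $z$, with $[z-\delta,z+\delta]\subset U$. The leaf through any point of $T_0$ meets one of the intervals $(z-\delta,z+\delta)$. By compactness, finitely many intervals and finitely many words suffice for all of $T_0$.

Let $1\leq r\leq R$. By Lemma \ref{compact}(2), $|B(Cr)\cap T_0|\geq c\,v(r)/r$. Hence one of the finitely many half-intervals $I=(z-\delta,z)$ or $(z,z+\delta)$ satisfies $|B(Cr)\cap I|\geq c\,v(r)/r$. Lemma \ref{gap} gives
$$|B(CR)\cap I|\geq c\,\frac Rr\cdot\frac{v(r)}r,$$
and Lemma \ref{compact}(3), applied to $E=\overline I\cap\overline L$, gives
$$v(CR)\geq c\,R^2\,\frac{v(r)}{r^2}.$$
Put $w(n)=\max_{1\leq r\leq n}v(r)/r^2$. Then $v(n)\leq n^2w(n)\leq Cv(Cn)$ for $n\geq1$.
\end{proof}

This proves the ``only if'' part of Theorem \ref{one}.

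\section{Sufficient conditions}

\subsection{Scheme of the construction}\label{scheme}

To a sequence $\omega\in\{0,1\}^\N$ we associate a rooted tree $\Gamma_\omega$, and Lemma \ref{tree} shows that these trees have all growth types. In Lemma \ref{code}, the vertices of all the trees are coded by points of one Cantor set in the plane, and their edges by three piecewise affine maps. Suspending this dynamics proves Theorem \ref{two}(1). Plumbing spheres along it proves Theorem \ref{two}(2). The codimension one examples are given in subsection \ref{circle}.

\subsection{Trees of prescribed growth}

The vertices of $\Gamma_\omega$ are the pairs $(n,u)$, where $n\in\N$ and $u\in\{2,3\}^\ell$ is a string of length $\ell\geq0$ such that $\omega_n=\dots=\omega_{n+\ell-1}=1$. The root is $(0,\emptyset)$. Join $(n,\emptyset)$ to $(n+1,\emptyset)$; these edges form the \emph{trunk}. Join $(n,u)$ to $(n,u2)$ and $(n,u3)$ when these are vertices. Thus the trunk carries at position $n$ a complete binary tree, whose depth is the length of the run of $1$'s starting at $\omega_n$. A maximal run of length $h$ accounts for fewer than $2^{h+2}$ vertices off the trunk.

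\begin{lem}\label{tree}
If $n\preceq v\preceq2^n$, there is a sequence $\omega$, with $\omega_0=0$ and with all runs of $1$'s finite, such that $\Gamma_\omega$ has the growth type of $v$.
\end{lem}

\begin{proof}
We may assume that $1\leq v(n)\leq2^{An}$ for $n\geq1$, where $A$ is an integer. Put $h_j=\lfloor\log_2v(2^j)\rfloor\leq A2^j$ for $j\geq0$, and $h_{-1}=0$. For each $j$ with $h_j>h_{j-1}$, place a run of $h_j$ ones starting at position $2A2^j$. Put zeros elsewhere. The runs are separated by zeros, and their lengths are distinct.

Let $V(n)$ be the size of the ball of radius $n\geq1$ about the root. A run which starts at a position at most $n$ has $2^{h_j}\leq v(n)$. Summing a geometric series gives $V(n)\leq n+1+8v(n)$.

Conversely, let $j$ be the least integer with $2^j\geq n$. Either $h_j=0$, or a run of length $h_j$ starts at a position at most $2A2^j$. So $V(6An)\geq V(3A2^j)\geq2^{h_j}\geq v(n)/2$.
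\end{proof}

\subsection{Coding the trees}

Let $\Omega=\{0,1,2,3,4\}^\Z$, and write its elements as $\dots x_{-2}x_{-1}|x_0x_1\dots$. Consider the following three injective maps between open and closed subsets of $\Omega$, which we call \emph{moves}:
\begin{align*}
\sigma&:\ \dots b\,|\,e\dots\ \longmapsto\ \dots b\,e\,|\dots&&\text{for }b\in\{0,1,4\},\ e\in\{0,1\},\\
\alpha_i&:\ \dots|\,1\dots\ \longmapsto\ \dots i\,|\dots&&\text{for }i=2,3.
\end{align*}
The symbols hidden in the dots are unchanged. Code the vertex $(n,u)$ of $\Gamma_\omega$, with $u$ of length $\ell$, by
$$\dots444\,\omega_0\dots\omega_{n-1}\,u\ |\ \omega_{n+\ell}\,\omega_{n+\ell+1}\dots$$

\begin{lem}\label{code}
The coding identifies $\Gamma_\omega$ with a connected component of the graph on $\Omega$ in which each point is joined to its images under the moves.
\end{lem}

\begin{proof}
The coding is injective, since $n$ and $u$ can be read from the left half. The move $\sigma$ applies to the code of $(n,u)$ exactly when $u$ is empty, and gives the code of $(n+1,\emptyset)$. Its inverse applies exactly when $u$ is empty and $n\geq1$. The move $\alpha_i$ applies exactly when $\omega_{n+\ell}=1$, and appends $i$ to $u$. Its inverse applies exactly when $u$ ends with $i$, and deletes this letter.
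\end{proof}

Embed $\Omega$ in the unit square by
$$x\longmapsto\Big(\sum_{i\geq1}2x_{-i}\,9^{-i},\ \sum_{i\geq1}2x_{i-1}\,9^{-i}\Big).$$
A cylinder, obtained by fixing finitely many consecutive symbols on each side of the bar, spans a closed rectangle. Disjoint cylinders span disjoint rectangles. The domain of a move is a finite union of cylinders, on each of which the move is the restriction of an affine map with positive diagonal linear part. This way of realizing symbolic rules in the plane is due to C. Moore \cite{Mo}.

\subsection{Suspension}

Embed $\Omega\times\Z/2$ in two disjoint squares of $\R^2$. For each move $\mu$ and each $\varepsilon\in\Z/2$, consider the involution of $\Omega\times\Z/2$ which exchanges $(x,\varepsilon)$ and $(\mu(x),\varepsilon+1)$ for $x$ in the domain of $\mu$, and fixes all other points. It sends finitely many disjoint rectangles onto finitely many disjoint rectangles, by orientation preserving affine maps. By the disc theorem and isotopy extension, it extends to a compactly supported $C^\infty$ diffeomorphism of $\R^2$.

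We obtain six diffeomorphisms of $S^2$, and so an action of the free group $F_6$. By Lemma \ref{code}, the orbit of the root of $\Gamma_\omega$, taken with $\varepsilon=0$, is a copy of $\Gamma_\omega$ in which $\varepsilon$ is the parity of the distance to the root. Its Schreier graph differs from $\Gamma_\omega$ only by loops and double edges.

The fundamental group of the closed orientable surface $\Sigma$ of genus $6$ maps onto $F_6$. The suspension of the resulting action is a $C^\infty$ codimension two foliation of an $S^2$-bundle over $\Sigma$. Each leaf is quasi-isometric to the Schreier graph of the corresponding orbit. By Lemma \ref{tree}, every growth type between linear and exponential occurs. Multiplying the leaves by a torus $\mathbb T^{p-2}$, and the transversal by $\mathbb T^{q-2}$, proves Theorem \ref{two}(1).

\subsection{Plumbing}

Partition $\Omega$ into the cylinders $\Omega_i$ on which $(x_{-2},x_{-1},x_0)$ is constant. Enclose them in disjoint open rectangles $V_i$. Each move, and each inverse of a move, is defined either on all of $\Omega_i$ or nowhere on it. Let $P_i$ be the sphere $S^p$ with one open round ball removed for each move or inverse move $\mu$ defined on $\Omega_i$. Call $\partial_\mu$ the corresponding boundary sphere, and identify it with the unit sphere $S^{p-1}$.

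Each move $\mu$ extends, by the affine formulas, to a diffeomorphism from a small neighbourhood $O_\mu\subset\bigcup V_i$ of its domain onto a neighbourhood of its range in $\bigcup V_i$. We take these neighbourhoods inside the rectangles on which $\mu$, respectively $\mu^{-1}$, is defined. In the disjoint union of the products $P_i\times V_i$, glue $\partial_\mu\times\{y\}$ to $\partial_{\mu^{-1}}\times\{\mu(y)\}$ for all $y\in O_\mu$, by the identity of $S^{p-1}$. Delete the boundary points which have not been glued.

The result is an open manifold with a $C^\infty$ codimension two foliation $\mathcal G$, whose leaves are made of the slices $P_i\times\{y\}$. The set $\Lambda=\bigcup P_i\times\Omega_i$ is compact and saturated. By Lemma \ref{code}, it contains a leaf obtained by plumbing the pieces $P_i$ along $\Gamma_\omega$. This leaf is quasi-isometric to $\Gamma_\omega$. If $\omega$ is as in Lemma \ref{tree}, cutting an edge of the trunk leaves a finite subtree on the side of the root, and the corresponding part of the leaf is a disc. So the leaf is an increasing union of discs, and is diffeomorphic to $\R^p$, as in \cite{GP}. All these leaves pass through the same product $P_i\times V_i$, since $\omega_0=0$. We keep only the connected component which contains it.

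It remains to close up the manifold. We use W. Thurston's theorem \cite{Th} in its relative form: \em let a manifold $N$ carry a $C^\infty$ Haefliger structure of codimension at least two, together with a bundle epimorphism from $TN$ onto its normal bundle. Suppose that near a closed set the structure is a foliation, and the epimorphism is its differential. Then $N$ has a $C^\infty$ foliation which agrees with the given one near that set.\em

Let $W$ be a compact connected domain with smooth boundary which contains $\Lambda$ in its interior. Let $DW$ be the boundary of $W\times[0,1]$ with corners rounded, let $\pi:DW\to W$ be the projection, and let $N=DW\times S^1$. The products of leaves of $\mathcal G$ with points form a codimension three foliation of $W\times S^1$. Its pull-back by $\pi\times\mathrm{id}$ is a Haefliger structure on $N$ with normal bundle $\pi^*\nu\oplus\R$, where $\nu$ is the normal bundle of $\mathcal G$. Identifying $TS^1$ with the normal line of $DW$ in $W\times\R$ gives
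$$TN\cong T(DW)\oplus\R\cong\pi^*TW\oplus\R\longrightarrow\pi^*\nu\oplus\R.$$
Near $\Lambda\times\{1\}\times S^1$, the structure is a foliation and this epimorphism is its differential. Thurston's theorem yields a codimension three foliation of the closed manifold $N$ among whose leaves are all the leaves of $\Lambda$. Multiplying the transversal by $\mathbb T^{q-3}$ proves Theorem \ref{two}(2).

\subsection{End of the proof of Theorem \ref{one}}\label{circle}

Let $w$ be nondecreasing, with $n^2w(n)$ superpolynomial and at most exponential. We may assume that $w(0)=1$ and $w(n)\leq2^{An}$ for an integer $A$. Define
$$m(0)=0,\qquad m(n+1)=\min\{m(n)+1,\ \lfloor\log_2w(n+1)\rfloor\}.$$
Then $m$ is nondecreasing, $m(n)\leq n$ and $2^{m(n)}\leq w(n)$. Between $n$ and $(A+1)n$, either $m$ increases at every step, or it reaches $\lfloor\log_2w\rfloor$. In both cases $m((A+1)n)\geq\lfloor\log_2w(n)\rfloor$. So $n^22^{m(n)}$ has the growth type of $n^2w(n)$. In particular, $t_k=2^{-m(k)}$ decays faster than every power of $k$.

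Let $\phi_t$ be the flow of a smooth vector field on $[0,1]$ which is positive on $(\frac14,\frac34)$ and zero elsewhere. Define two diffeomorphisms of $\R$ by $f(x)=x+1$ and
$$g(x)=\begin{cases}k+\phi_{t_k}(x-k)&\text{if }x\in[k,k+1],\ k\in\N,\\ x&\text{if }x\leq0.\end{cases}$$
The function $g(x)-x$ and all its derivatives decay faster than every power of $|x|$. Hence, in the coordinate $1/x$, both $f$ and $g$ extend to $C^\infty$ diffeomorphisms of the circle $\R\cup\{\infty\}$.

Write $(k,s)$ for the point $k+\phi_s(\frac12)$; distinct pairs give distinct points. Then $f(k,s)=(k+1,s)$. Also $g(k,s)=(k,s+t_k)$ for $k\geq0$, and $g(k,s)=(k,s)$ for $k<0$. So in the orbit of $(0,0)$, every point at distance at most $n$ satisfies
$$|k|\leq n,\qquad |s|\leq n,\qquad s\in2^{-m(n)}\Z.$$
Conversely, any such point with $s\geq0$ is reached in at most $5n$ steps. Add the integer part of $s$ at $k=0$. Then walk to $k=n$, adding the binary digits of $s$ on the way; this is possible because $m$ takes every value from $0$ to $m(n)$. Finally walk to the required position $k$.

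The orbit therefore has the growth type of $n^22^{m(n)}$. Suspending $f$ and $g$ over the surface of genus two gives a $C^\infty$ codimension one foliation of a closed $3$-manifold with a leaf of growth type $n^2w(n)$. Together with Proposition \ref{square}, this proves Theorem \ref{one}.

\end{document}
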